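\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\mero}{\mathrm{mero}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hgt}{ht}
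\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Cycle Integrals and Abel--Jacobi Images of CM Cycles]{Irrationality of Cycle Integrals and of Abel--Jacobi Images of CM Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost all CM cycles on a Kuga--Sato variety over a modular curve, or over a Shimura curve over $\IQ$, have complex Abel--Jacobi image of infinite order. This holds in every even weight at least $4$ and in the component of each newform separately, and the images generate a group of infinite rank. As a consequence, if there is a non-zero cusp form of the given weight, then almost all of the meromorphic modular forms attached to CM points have an irrational cycle integral. The proof rests on a counting theorem for linear relations between integrals on a curve, which needs no bound for the coefficients of the relations.
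\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For negative discriminant $D$, Zagier's series $f_{\kappa, D}$ is a meromorphic modular form of weight $2\kappa$ with poles at CM points, see \cite{Bengoechea}. Alfes-Neumann, Bringmann and Schwagenscheidt \cite{ABS} and L\"obrich and Schwagenscheidt \cite{LS} found that suitable linear combinations of its integrals over closed geodesics are rational. A version for signature $(2,2)$ was obtained in \cite{ADKS}, and Kiefer \cite{Kiefer} developed locally and polar harmonic Maass forms in signature $(2,n)$ with such results in mind. In these rationality theorems the linear combination is chosen so that cusp forms do not contribute. One expects irrational numbers when they do.

In weight $2$ this is a question about Heegner points on a Jacobian, where Abel's theorem and transcendence theory for algebraic groups are available, compare \cite{BO}. In higher weight the Heegner points become CM cycles on a Kuga--Sato variety, and the Jacobian becomes an intermediate Jacobian. This complex torus carries no Galois action, and no bound is known for the order of a torsion image. Schoen \cite{Schoen} proved that CM cycles generate a subgroup of infinite rank in the Griffiths group of a Kuga--Sato threefold, and his method was extended in \cite{Besser}, \cite{BDLP}, \cite{Lilienfeldt}. It shows that certain complex Abel--Jacobi images have \emph{large or infinite} order and then passes to \'etale cohomology. It does not decide whether these images are torsion, and we know of no earlier result that does so in weight at least $4$.

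In this paper we show that almost all of them have infinite order. \\

Let $B$ be an indefinite quaternion algebra over $\IQ$, possibly $M_2(\IQ)$, with maximal order $\calO$. The elements of trace zero in $\calO$ form a lattice $L$ of signature $(2,1)$ for $q = -\det$. Each $\lambda \in L$ defines a quadratic polynomial $\lambda(\tau)$ of discriminant $4q(\lambda)$. If $q(\nu) < 0$, then $\nu(\tau)$ vanishes at a CM point $T_\nu \in \IH$. Let $\Gamma \subseteq \calO^1$ be a congruence subgroup and let $k_\nu$ be the field of definition of $T_\nu$ on $\Gamma \bs \IH$. The set $\calN(X)$ of $\Gamma$-orbits of primitive $\nu \in L$ with $0 < -q(\nu) \leq X$ has $\asymp X^{3/2}$ elements. A property holds for \emph{almost all} $\nu$ if it fails for $o(X^{3/2})$ of them.

Fix $\kappa \geq 2$. The periods of a cusp form $f \in S_{2\kappa}(\Gamma)$ span a finite-dimensional $\IQ$-vector space $\Lambda_f \subseteq \IC$, and every $\nu$ has an Abel--Jacobi integral $a_f(\nu) \in \IC/\Lambda_f$. For modular curves it is
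$$a_f(\nu) = \int_{i\infty}^{T_\nu} f(\tau) \nu(\tau)^{\kappa - 1} d\tau.$$
We call $f$ \emph{algebraic} if $f(\tau) d\tau^\kappa$ is defined over $\Qbar$. Every newform is a multiple of an algebraic form. Our main result is the following.

\begin{thm}[see Theorem \ref{thm:single}]\label{thm:A}
Let $f \neq 0$ be algebraic and let $W \supseteq \Lambda_f$ be a finite-dimensional $\IQ$-subspace of $\IC$. Then $a_f(\nu) \notin W$ for almost all $\nu$. More precisely, there is $\delta > 0$ such that for almost all $\nu$ we have $a_f(\nu) \notin KW$ for every extension $K/k_\nu$ of degree at most $\lvert q(\nu) \rvert^\delta$.
\end{thm}

For torsion-free $\Gamma$ let $\calW_\Gamma$ be the Kuga--Sato variety of dimension $2\kappa - 1$ and $Z_\nu$ the CM cycle above $T_\nu$. Then $a_f(\nu)$ is the value of the complex Abel--Jacobi image $\AJ(Z_\nu)$ on the holomorphic form attached to $f$.

\begin{thm}[see Theorem \ref{thm:AJ}]
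Assume $S_{2\kappa}(\Gamma) \neq 0$. Then $\AJ(Z_\nu)$ has infinite order for almost all $\nu$, and these images generate a group of infinite rank. Given $\eps > 0$, the number of $\nu \in \calN(X)$ with torsion image is $O(X^{1 + \eps})$ for all sufficiently small $\Gamma$.
\end{thm}

Clemens \cite{Clemens} found an Abel--Jacobi image of infinite rank on the very general quintic threefold. Here the variety and all cycles are defined over $\Qbar$.

The Abel--Jacobi integrals control the periods of the meromorphic modular form
$$\omega_\nu^{\mero}(\tau) = \sum_{\lambda \in \Gamma\nu} \lambda(\tau)^{-\kappa}.$$
This gives a converse to the rationality theorems. We normalize $\omega_\nu^{\mero}$ so that its periods around the poles are rational.

\begin{thm}[see Theorem \ref{thm:cycle}]
Assume $S_{2\kappa}(\Gamma) \neq 0$. For almost all $\nu$, the form $\pi^{-1} \lvert q(\nu) \rvert^{1/2} \omega_\nu^{\mero}$ has an irrational cycle integral. The same holds after adding an arbitrary cusp form to it.
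\end{thm}

Theorem \ref{thm:A} is deduced from a bound with a power saving for several cusp forms.

\begin{thm}[see Theorem \ref{thm:several}]
Let $f_1, \ldots, f_r \in S_{2\kappa}(\Gamma)$ be algebraic and linearly independent, and let $1 \leq s < r/2$. The number of $\nu \in \calN(X)$ for which all $\Lambda_{f_i}$ and $a_{f_i}(\nu)$ together span a $k_\nu$-vector space of dimension at most $s$ is
$$O\Big(X^{1 + \frac{s+2}{r - 2s} + \eps}\Big).$$
\end{thm}

The $G$-function method of Siegel, Bombieri \cite{Bombieri} and Andr\'e \cite{Andre} excludes such relations at points that are very close to a base point in terms of their degree. See \cite{BBU} for a recent application to Hodge generic points. Typical CM points are not of this kind, so we treat many of them at once, as in the method of Gelfond and Schneider and in the counting results of \cite{Surroca}. In contrast to the latter, the values in question need not be algebraic, and the relations between them have unknown height.

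We use the box principle, in the manner of Waldschmidt \cite{Waldschmidt}, to find one polynomial in the integrals which is small on a whole disc. At a point where the integrals span a small space, we form a Wronskian of translates of this polynomial. The transcendental constants cancel in this Wronskian, so its Taylor coefficients are algebraic and small. It therefore vanishes to high order, and a zero estimate of Shidlovsky's type limits the number of such points. We then pass from several forms to one form by moving the CM points along a split prime.

\subsection{Outlook}

We prove irrationality and lower bounds for degrees, but not transcendence. We also cannot name a single $\nu$ to which Theorem \ref{thm:A} applies. An analogue of \cite{BO} in higher weight would concern twisted sums of $a_f(\nu)$ over whole Galois orbits. Such sums are not covered here, and they do satisfy many relations, see \cite{Du}. For $n \geq 2$ the algebraic cycles in signature $(2,n)$ are not points, and our argument does not apply to them. We expect that it extends to Shimura curves over totally real fields.

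\subsection{Outline}

Section \ref{sec:modular} collects the facts on CM points and periods that we need. Section \ref{sec:counting} contains the counting theorem and can be read on its own. In Section \ref{sec:AJ} we apply it to Abel--Jacobi integrals and CM cycles. Section \ref{sec:cycle} treats the cycle integrals.

\section{Orthogonal Modular Forms in Signature $(2,1)$}\label{sec:modular}

\subsection{CM Points}

All number fields are subfields of $\IC$. We identify $B \otimes \IR$ with $M_2(\IR)$ and take $\calO = M_2(\IZ)$ if $B = M_2(\IQ)$. The group $B^1$ of elements of norm one acts on $V = L \otimes \IQ$ by conjugation, which we write as $\gamma\lambda$. For $\lambda = \left(\begin{smallmatrix} a & b \\ c & -a \end{smallmatrix}\right) \in V(\IC)$ put
$$\lambda(\tau) = \det\Big(\tbinom{\tau}{1}, \lambda \tbinom{\tau}{1}\Big) = c\tau^2 - 2a\tau - b.$$
Then $(\gamma\lambda)(\gamma\tau) = j(\gamma, \tau)^{-2} \lambda(\tau)$ with the usual factor of automorphy of $\SL_2(\IR)$. We write $\Gamma(N) \subseteq \calO^1$ for the principal congruence subgroup and always take $N \geq 3$, so that it is torsion-free.

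For an odd prime $p$ let $\calN_p(X) \subseteq \calN(X)$ be the subset on which $q(\nu)$ is a non-zero square modulo $p$.

\begin{lem}\label{lem:count}
We have $\lvert \calN(X) \rvert \asymp X^{3/2}$. For all $\eps > 0$ and $p_0$ there is a finite set $\mathcal{S}$ of primes $p > p_0$ such that, for large $X$, at most $\eps X^{3/2}$ elements of $\calN(X)$ lie outside $\bigcup_{p \in \mathcal{S}} \calN_p(X)$.
\end{lem}

\begin{proof}
The vectors with $0 < -q(\nu) \leq X$ and $T_\nu$ in a given compact disc are the lattice points in the dilate by $\sqrt{X}$ of a bounded region. There are $\asymp X^{3/2}$ of them, a positive proportion is primitive, and they equidistribute modulo every fixed integer. For large $p$, the proportion of $\nu \in L/pL$ for which $q(\nu)$ is a non-zero square is $(1 - p^{-2})/2 \geq 4/9$. So the proportion which avoids this for all $p \in \mathcal{S}$ is at most $(5/9)^{\lvert \mathcal{S} \rvert}$. This proves the lemma if $\Gamma \bs \IH$ is compact.

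If $B = M_2(\IQ)$, the vectors with $\lvert \Re T_\nu \rvert \leq 1/2$ and $\Im T_\nu \geq y \geq 1$ satisfy $0 < \lvert c \rvert \leq \sqrt{X}/y$, $\lvert a \rvert \leq \lvert c \rvert$ and $\lvert bc \rvert \leq 2X$. Their number is $O(X^{3/2}/y)$, and we choose $y$ large.
\end{proof}

\subsection{Periods and Abel--Jacobi Integrals}

Put $m = \kappa - 1 \geq 1$. Let $\calP$ be the $\IQ$-span of the polynomials $\lambda^m = \lambda(\tau)^m$ with $\lambda \in V$. It is a $\IQ$-form of the irreducible representation $\calP_\IC$ of $\SL_2(\IC)$ on polynomials of degree at most $2m$.

A \emph{chain} is a finite sum $c = \sum_j [\alpha_j, \beta_j] \otimes P_j$, where $P_j \in \calP$ and $\alpha_j, \beta_j$ are points of $\IH$ or cusps. For $f \in S_{2\kappa}(\Gamma)$ we put
$$\int_c f = \sum_j \int_{\alpha_j}^{\beta_j} f(\tau) P_j(\tau) d\tau, \qquad \partial c = \sum_j (\beta_j - \alpha_j) \otimes P_j \in (\mathrm{Div}(\IH) \otimes \calP)_\Gamma,$$
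where cusps are dropped from $\partial c$. Let $\Lambda_f = \Lambda_{f, \Gamma}$ be the set of all $\int_c f$ with $\partial c = 0$. It is a quotient of the first Borel--Moore homology of $\Gamma \bs \IH$ with coefficients in $\calP$, so it has finite dimension over $\IQ$. Since $\calP_\Gamma = 0$, every $\tau \otimes P$ is the boundary of a chain with endpoints in $\Gamma\tau$.

\begin{defn}
For $\nu \in V$ with $q(\nu) < 0$, the \emph{Abel--Jacobi integral} $a_f(\nu) = a_{f, \Gamma}(\nu) \in \IC/\Lambda_f$ is the class of $\int_c f$, where $\partial c = T_\nu \otimes \nu^m$.
\end{defn}

Let $\gamma \in B^1$ and let $\Gamma'$ be a congruence subgroup with $\gamma\Gamma'\gamma^{-1} \subseteq \Gamma$. Applying $\gamma$ to chains gives
\begin{align}
\Lambda_{f \vert \gamma, \Gamma'} \subseteq \Lambda_{f, \Gamma}, \qquad a_{f \vert \gamma, \Gamma'}(\nu) \equiv a_{f, \Gamma}(\gamma\nu) \pmod{\Lambda_{f, \Gamma}}. \label{eq:functorial}
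\end{align}

Fix $\tau_0 \in \IH$. The functionals
\begin{align}
\phi_\gamma(P) = \int_{\tau_0}^{\gamma^{-1}\tau_0} f(\tau) P(\tau) d\tau, \qquad \gamma \in \Gamma, \label{eq:cocycle}
\end{align}
satisfy $\phi_{\gamma\gamma'} = \phi_\gamma \circ \gamma' + \phi_{\gamma'}$. By the theorem of Eichler and Shimura, this defines an injective linear map $S_{2\kappa}(\Gamma) \to H^1(\Gamma, \calP_\IC^\vee)$. The next lemma is standard.

\begin{lem}\label{lem:dense}
Let $\phi^{(1)}, \ldots, \phi^{(r)}$ be cocycles whose classes in $H^1(\Gamma, \calP_\IC^\vee)$ are linearly independent. Then the elements $(\gamma, \phi^{(1)}_\gamma, \ldots, \phi^{(r)}_\gamma)$ are Zariski dense in $\SL_2(\IC) \ltimes (\calP_\IC^\vee)^r$.
\end{lem}

\begin{proof}
Their closure is a subgroup which maps onto $\SL_2(\IC)$. The kernel is a subrepresentation of $(\calP_\IC^\vee)^r$, hence equal to $\calP_\IC^\vee \otimes E$ for a subspace $E \subseteq \IC^r$. If $E \neq \IC^r$, a non-trivial linear combination of the $\phi^{(i)}$ extends to an algebraic cocycle of $\SL_2(\IC)$. Such a cocycle is a coboundary, a contradiction.
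\end{proof}

\subsection{The Universal Abelian Surface}\label{sec:surface}

We use Shimura's models of the curves $Y = \Gamma \bs \IH$ over number fields $k$, see \cite{Shimura}, and we enlarge $k$ when convenient. Thus $k_\nu = k(T_\nu)$. The maps between these curves induced by elements of $B^1$ are defined over $\Qbar$. Hence the algebraic cusp forms, which span $S_{2\kappa}(\Gamma)$, are preserved by $f \mapsto f \vert \gamma$ for $\gamma \in B^1$.

If $\Gamma$ is torsion-free, then $Y$ carries a principally polarized abelian scheme $A$, defined over $k$, with fibres $A_\tau = \IC^2/\calO\binom{\tau}{1}$. The space $V$ acts on $H_1(A_\tau, \IQ) = B$ by right multiplication. This identifies the flat bundle $\calV = \Gamma \bs (\IH \times V(\IC))$ with the bundle of $\calO$-linear endomorphisms of trace zero of the de Rham homology of $A$. So $\calV$ is defined over $k$ and is a direct summand of a Gauss--Manin connection. Up to sign, the map $\lambda \mapsto \lambda(\tau)\partial/\partial\tau$ is the inverse of the Kodaira--Spencer isomorphism onto $\calV/F^0\calV$. Therefore
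$$\eta_f(\lambda) = f(\tau)\lambda(\tau)^m d\tau$$
is a section of $\Sym^m \calV^\vee \otimes \Omega^1_Y$ which is defined over $\Qbar$ if $f$ is algebraic.

Fix a non-constant $t \in k(Y)$ and write $\hgt(z)$ for the absolute logarithmic Weil height of $t(z)$.

\begin{lem}\label{lem:CM}
Let $\Gamma = \Gamma(N)$ and $\nu \in \calN(X)$. Then $\hgt(T_\nu) \ll_\eps X^\eps$ and $[k_\nu : \IQ] \ll_\eps X^{1/2 + \eps}$. The vector $\nu \in \calV_{T_\nu}$ is defined over an extension of $k_\nu$ of bounded degree.
\end{lem}

\begin{proof}
Let $q(\nu) = -D$. Right multiplication by $\nu$ is the endomorphism $\pm\sqrt{-D}$ of $A_{T_\nu}$. All endomorphisms of an abelian surface are defined over an extension of bounded degree \cite{Silverberg}, which gives the last claim. By Shimura's reciprocity law, $[k_\nu : k]$ is at most a constant times the class number of $\IZ[\sqrt{-D}]$, which is $\ll D^{1/2 + \eps}$.

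If we multiply the lattice of $A_{T_\nu}$ by the ring of integers of $\IQ(\sqrt{-D})$, we obtain an isogeny of degree at most $(2D)^4$ onto a product of two elliptic curves with complex multiplication by this ring. Their stable Faltings height is $\ll D^\eps$ by the Chowla--Selberg formula and Siegel's lower bound for $L(1, \chi)$. The isogeny changes the Faltings height by $O(\log 2D)$. The bound for $\hgt(T_\nu)$ now follows from the comparison of the Faltings height with a Weil height \cite{Faltings}, since $Y$ is finite over the moduli space of abelian surfaces.
\end{proof}

\section{Counting Linear Relations on a Curve}\label{sec:counting}

In this section we bound the number of algebraic points at which integrals with coefficients in a Gauss--Manin connection span a space of small dimension. The notation is independent of Section \ref{sec:modular}.

\subsection{The Counting Theorem}

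Let $\overline{Y}$ be a smooth projective geometrically connected curve over a number field $k$ and let $U \subseteq \overline{Y}$ be a non-empty affine open subset. Fix a non-constant $t \in k(\overline{Y})$ and let $\hgt(z)$ be the height of $t(z)$. Let $(\calV, \nabla)$ be a direct summand of rank $n$ of the Gauss--Manin connection of a smooth projective $U$-scheme. Let $m \geq 1$ and
$$\eta_1, \ldots, \eta_r \in H^0(U, \Sym^m\calV^\vee \otimes \Omega^1_U).$$
We grade the ring $\calA$ of regular functions on $\calV \times \mathbb{A}^r$ by giving degree $1$ to $\calV^\vee$ and degree $m$ to the coordinates $x_1, \ldots, x_r$ of $\mathbb{A}^r$. A \emph{leaf} is a germ of a holomorphic section $(\lambda, x)$ of $\calV \times \mathbb{A}^r$ with $\nabla\lambda = 0$ and $dx_i = \eta_i(\lambda)$. We call a leaf \emph{generic} if the ideal of functions in $\calA_\IC$ vanishing on it is stable under all translations of $x$ and contains no non-zero homogeneous element.

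Let $\calD = \{\lvert u \rvert \leq 1\} \subseteq \overline{Y}(\IC)$ be a closed coordinate disc. Let $\xi = (\xi_1, \ldots, \xi_r)$ consist of meromorphic sections of $\Sym^m\calV^\vee$ near $\calD$, holomorphic at the points of $U$, with $\nabla\xi_i = \eta_i$. The graph of $\xi$ is then a union of leaves. Fix $1 \leq s < r/2$.

\begin{defn}
Let $d \geq 2$ and $h \geq \log d$. A point $z \in U(\Qbar) \cap \calD$ with $\lvert u(z) \rvert \leq 1/4$ and $\hgt(z) \leq h$ is \emph{exceptional} if there are a number field $K \supseteq k(z)$ with $[K : \IQ] \leq d$ and a vector $\lambda \in \calV_z(K)$ such that
\begin{enumerate}[(i)]
\item the leaf through $(z, \lambda, \xi(\lambda))$ is generic, and
\item the numbers $\xi_1(\lambda), \ldots, \xi_r(\lambda)$ span a $K$-vector space of dimension at most $s$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:counting}
The number of exceptional points is $O\big((d^2h)^{1 + \frac{s + n - 1}{r - 2s}}\big)$, with a constant independent of $d$ and $h$.
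\end{thm}

Below, $C$ denotes positive constants which depend only on the data fixed before the definition. The same holds for the constants in $\ll$ and $\asymp$.

\subsection{Taylor Coefficients Along a Leaf}

After removing finitely many points we may assume that $\calV$ is trivial and that $t$ makes $U$ finite \'etale over $\operatorname{Spec} k[t, 1/P]$, where $P \in \IZ[t]$ is non-constant. Then
$$\calA = \calO(U)[y_1, \ldots, y_n, x_1, \ldots, x_r].$$
Differentiation with respect to $t$ along the leaves is a derivation $\partial$ of $\calA$. It preserves the grading and commutes with all $\partial/\partial x_i$.

Let $e$ be a basis of $\calO(U) \oplus \bigoplus_i \calO(U)y_i$ over $k[t, 1/P]$, written as a column, and define matrices $G_j$ by $\partial^j e = G_j e$. Replacing $P$ by a power, we may assume that $PG_1$ has polynomial entries. If $g$ bounds the degrees of $P$ and $PG_1$, then $P^jG_j$ has polynomial entries of degree at most $gj$. The system $\partial e = G_1e$ is a direct summand of a Gauss--Manin connection over $k[t, 1/P]$. By a theorem of Andr\'e, see \cite[Chapters IV and V]{Andre} and \cite{AB}, it satisfies Galochkin's condition: there are positive integers $b_j \leq C^j$ with $b_j \mid b_{j+1}$ such that
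\begin{align}
b_j P^j G_j/j! \quad \text{has algebraic integers as coefficients}. \label{eq:Galochkin}
\end{align}

Let $z \in U(K)$. For a place $v$ of $K$ let $\lvert \cdot \rvert_v$ extend the usual absolute value of $\IQ$, and let $n_v$ be the local degree. Put
$$\lVert z \rVert_v = \max(1, \lvert t(z) \rvert_v), \qquad \rho_v = c_v \lvert P(t(z)) \rvert_v \lVert z \rVert_v^{-g},$$
where $c_v = 1$ for finite $v$ and $c_v = c$ for infinite $v$. Then $\rho_v \leq 1$ for finite $v$. We choose $c > 0$, independently of $z$, so small that the following hold.
\begin{enumerate}[(a)]
\item For infinite $v$ we have $2\rho_v \leq 1$, and the disc $\lvert t - t(z) \rvert_v \leq 2\rho_v$ contains no root of $P$.
\item If $v$ is the place given by $K \subseteq \IC$ and $\lvert u(z) \rvert \leq 1/4$, then the lift of this disc through $z$ lies in $\{\lvert u \rvert \leq 1/3\}$.
\end{enumerate}
Condition (b) can be met because $t$ is a finite map, so that a connected set with small image is small. The product formula gives
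\begin{align}
\sum_v n_v \log \lVert z \rVert_v = [K : \IQ] \hgt(z), \qquad \sum_v n_v \log \rho_v^{-1} \leq C [K : \IQ](1 + \hgt(z)). \label{eq:heights}
\end{align}

\begin{lem}\label{lem:Taylor}
For $\ell' \geq 1$ there are positive integers $B_j$ with $\log B_j \leq Cj\log(2\ell')$ and the following property. Let $\lambda \in \calV_z(K)$ and let $\psi \in \calA_K$ have degree at most $\ell'$. Write $\sum_j c_{ij}(t - t(z))^j$ for the restriction of $t^i\psi$ to the leaf through $(z, \lambda, 0)$. Then $c_{ij} \in K$ and
$$\lvert c_{ij} \rvert_v \leq C_v \lVert z \rVert_v^i \rho_v^{-j} \cdot \begin{cases} \lvert B_j \rvert_v^{-1} & \text{if $v$ is finite,} \\ 2^i & \text{if $v$ is infinite.} \end{cases}$$
Here $C_v$ is independent of $i$ and $j$, and $C_v = 1$ for all but finitely many $v$.
\end{lem}

\begin{proof}
The differential equations and the initial values are defined over $K$, so $c_{ij} \in K$. For infinite $v$, the series of $\psi$ converges beyond the radius $\rho_v$ by (a), and we apply Cauchy's estimate.

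Let $v$ be finite. The $j$th Taylor coefficient of $t^i$ is bounded by $\lVert z \rVert_v^i$. That of an element of $K[t, 1/P]$ is bounded by $C_v\rho_v^{-j}$, because all coefficients of $P/P(t(z))$ are bounded by $\rho_v^{-1}$. Put $b_j' = \mathrm{lcm}(1, \ldots, j)\, b_j^{m+1}$. By \eqref{eq:Galochkin}, the $j$th coefficient of an entry of $e$ is bounded by $C_v\rho_v^{-j}\lvert b_j \rvert_v^{-1}$. Integrating $\partial x_i$, we see that the $j$th coefficient of $x_i$ is bounded by $C_v\rho_v^{-j}\lvert b'_j \rvert_v^{-1}$.

Now $\psi$ is a $K[t, 1/P]$-linear combination of products of at most $\ell' + 1$ of these functions. If $j_1 \geq j_2 \geq \ldots$ have sum at most $j$, then $j_a \leq j/a$. So we can take $B_j = \prod_{a = 1}^{\ell' + 1} b'_{\lfloor j/a \rfloor}$.
\end{proof}

\subsection{The Auxiliary Function}

We fix $d$, $h$ and two positive integers $\ell$, $\sigma$, to be chosen at the end. A further integer $w$ tends to infinity, and the terms $o(w)$ and $O(1)$ may depend on everything except $w$. Let $\calA_\ell$ be the part of $\calA$ of degree $m\ell$ and put
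$$N = \operatorname{rank}_{\calO(U)} \calA_\ell \asymp \ell^{n + r - 1}, \qquad N_0 = \binom{m\ell + n - 1}{n - 1} \asymp \ell^{n-1}, \qquad R = \binom{\ell + s}{s} \asymp \ell^s,$$
$$M = \sigma w, \qquad H = \big\lceil \exp(3N_0\sigma^2 w/N) \big\rceil.$$

\begin{lem}\label{lem:auxiliary}
There is a non-zero $F \in \calA_\ell \cap \IZ[t, y, x]$, of degree at most $w$ in $t$ and with coefficients bounded by $H$, such that
$$\lvert F(z, \lambda, \xi(\lambda)) \rvert \leq H e^{Cw - M + o(w)} \max(1, \lvert t(z) \rvert)^w$$
locally uniformly for $z \in U(\IC)$ with $\lvert u(z) \rvert \leq 1/3$ and $\lambda \in \calV_z$.
\end{lem}

\begin{proof}
For any $F$ of this shape write $F(z, y, \xi(y)) = \sum_\alpha F_\alpha(z)y^\alpha$, where $\alpha$ runs over the $N_0$ exponents of degree $m\ell$. Let $\vartheta$ be a polynomial in $u$ whose zeros in $\calD$ are exactly the poles of $t$, with multiplicities. Then $\lvert \vartheta \rvert^{-1} \asymp \max(1, \lvert t \rvert)$ on $\calD$. There is a polynomial $\vartheta_0$ in $u$, independent of $w$ and without zeros in $U$, such that all $g_\alpha = \vartheta_0\vartheta^wF_\alpha$ are holomorphic on $\calD$. They are bounded there by some $Q = He^{Cw + o(w)}$.

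The first $M$ Taylor coefficients of the $g_\alpha$ in $u$ give a point of $[-Q, Q]^{2N_0M}$. Divide each side of this cube into $\lceil e^M \rceil$ equal parts. The number of $F$ with coefficients in $\{0, \ldots, H\}$ is
$$(H + 1)^{N(w+1)} > e^{3N_0M^2} \geq \lceil e^M \rceil^{2N_0M}.$$
So two of them fall into the same small cube. For their difference, the first $M$ coefficients of each $g_\alpha$ are bounded by $3Qe^{-M}$ and the others by $Q$. Hence $\lvert g_\alpha \rvert \leq 6Qe^{-M}$ for $\lvert u \rvert \leq 1/3$.
\end{proof}

\subsection{The Wronskian at an Exceptional Point}

Let $z$ be exceptional, with $K$ and $\lambda$ as in the definition. We write $G \vert_z \in \IC[[t - t(z)]]$ for the restriction of $G \in \calA_\IC$ to the leaf through $(z, \lambda, \xi(\lambda))$. By (ii) there are $\theta_i \in \IC$ and $\mathbf{e}_i \in K^r$ with
$$\xi(\lambda) = \theta_1\mathbf{e}_1 + \ldots + \theta_s\mathbf{e}_s.$$
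These data do not depend on $w$. Let $D_i$ be the derivative with respect to $x$ in the direction $\mathbf{e}_i$. We have $D^\beta F = 0$ for $\lvert \beta \rvert > \ell$, and $F \vert_z \neq 0$ by (i). So we can choose $F_1 = F, F_2, \ldots, F_{R'}$ among the $D^\beta F$, with $R' \leq R$, such that the $F_j \vert_z$ form a basis of the $\IC$-span of all $(D^\beta F) \vert_z$. Put
$$\Psi = \det(\partial^{i-1}F_j)_{1 \leq i,j \leq R'} \in \calA_K.$$
The series $\Psi \vert_z$ is the Wronskian of linearly independent power series, so it is non-zero. Let $T(z)$ be its order.

\begin{lem}\label{lem:invariance}
The series $\Psi \vert_z$ equals the restriction of $\Psi$ to the leaf through $(z, \lambda, 0)$. In particular, its coefficients lie in $K$.
\end{lem}

\begin{proof}
Let $I$ be the kernel of $G \mapsto G \vert_z$. It is stable under $\partial$, and by (i) it is stable under translations of $x$. The translation by $-\xi(\lambda)$ is $\Theta = \exp(-\sum_i \theta_iD_i)$. It induces an automorphism of $\calA_\IC/I$ which commutes with $\partial$. This automorphism preserves the span of the classes of the $F_j$ and is unipotent on it. Hence it fixes their Wronskian, that is, $(\Theta\Psi) \vert_z = \Psi \vert_z$. The left hand side is the restriction of $\Psi$ to the translated leaf.
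\end{proof}

\begin{lem}\label{lem:lower}
We have
$$M \leq dR\log H + CdRhw + Cd\big(h + \log(2R\ell)\big)T(z) + o(w).$$
\end{lem}

\begin{proof}
Put $T = T(z)$ and let $\alpha \in K^\times$ be the leading coefficient of $\Psi \vert_z$. By the Leibniz rule,
$$\Psi = \sum_{i \leq Rw} \sum_\psi a_{i, \psi}\, t^i\psi, \qquad a_{i, \psi} \in \IZ, \qquad \lvert a_{i, \psi} \rvert \leq H^Re^{o(w)},$$
where $\psi$ runs over a finite subset of $\calA_K$ which is independent of $w$ and has degree at most $\ell' = Rm\ell$. Lemmas \ref{lem:invariance} and \ref{lem:Taylor} give
\begin{align}
\lvert \alpha \rvert_v &\leq C_v \lVert z \rVert_v^{Rw}\rho_v^{-T} \lvert B_T \rvert_v^{-1} && \text{for finite } v, \nonumber \\
\lvert \alpha \rvert_v &\leq H^Re^{CRw + o(w)} \lVert z \rVert_v^{Rw}\rho_v^{-T} && \text{for infinite } v. \label{eq:infinite}
\end{align}
The vectors $\lambda$ and $\mathbf{e}_i$ enter only through $C_v$ and $o(w)$.

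At the place $v$ given by $K \subseteq \IC$ we estimate the determinant on the leaf through $(z, \lambda, \xi(\lambda))$ instead. On the disc of radius $\rho_v$ all its entries are bounded by $He^{Cw + o(w)} \lVert z \rVert_v^w$. This leaf lies in the graph of $\xi$. By (b), Lemma \ref{lem:auxiliary} bounds $F \vert_z$ on the disc of radius $2\rho_v$. By Cauchy's estimate, the entries of the first column therefore gain a factor $e^{-M}$. So at this place \eqref{eq:infinite} holds with an additional factor $e^{-M}$. Now apply the product formula to $\alpha$ and use \eqref{eq:heights}.
\end{proof}

\subsection{A Zero Estimate}

There are finitely many exceptional points by Northcott's theorem. Let $\mathcal{E}$ be a maximal set of exceptional points no two of which are conjugate over $k$.

\begin{lem}\label{lem:upper}
We have $\sum_{z \in \mathcal{E}} [k(z) : k]\, T(z) \leq CNw + O(1)$.
\end{lem}

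\begin{proof}
Let $N' \leq N$ be maximal such that $F, \partial F, \ldots, \partial^{N' - 1}F$ are linearly independent over $k(\overline{Y})$. Let $\mathbf{B}$ be the $N' \times N$ matrix of their coordinates in the monomial basis of $\calA_\ell$, and let $\Delta \in \calO(U)$ be a non-zero maximal minor. It is a polynomial in $t$ of degree at most $Nw$, with coefficients in a finite-dimensional subspace of $\calO(U)$ independent of $w$. So $\Delta$ has at most $CNw + O(1)$ zeros. Since $\Delta$ is defined over $k$, it suffices to prove that $T(z) \leq \ord_z\Delta + N^2$.

Call an $\calO(U)$-linear map $\phi : \calA_\ell \to \IC[[t - t(z)]]$ a solution if it commutes with $\partial$. The solutions form a $\IC$-vector space with a basis $\phi_1, \ldots, \phi_N$, and the matrix $\Phi$ of their values on the monomials is invertible over $\IC[[t - t(z)]]$. Let $E$ be the span of the $\phi_j(F)$. Its elements satisfy a linear differential equation of order $N'$, and the matrix $\mathbf{B}\Phi = (\phi_j(F)^{(i-1)})$ has rank $N'$. So $\dim E = N'$, and every maximal minor of $\mathbf{B}\Phi$ is a constant multiple of the Wronskian of $E$. By the Cauchy--Binet formula applied to $\mathbf{B} = (\mathbf{B}\Phi)\Phi^{-1}$, this Wronskian divides $\Delta$.

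If $o_1 < \ldots < o_{N'}$ are the orders of the non-zero elements of $E$, its Wronskian has order $\sum_i o_i - \binom{N'}{2}$. The maps $G \mapsto (D^\beta G) \vert_z$ are solutions, so the $F_j \vert_z$ span a subspace of $E$. The same formula for this subspace gives $T(z) \leq \sum_i o_i \leq \ord_z\Delta + N^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counting}]
Put $\sigma = \lceil C_1dRh \rceil$ and $\ell = \lceil C_2(d^2h)^{1/(r - 2s)} \rceil$. We first choose $C_1$ so large that the term $CdRhw$ in Lemma \ref{lem:lower} is at most $M/4$. Since $N/(N_0R^2) \asymp \ell^{r - 2s}$, we can then choose $C_2$ such that
$$12\, dRN_0\sigma \leq N \ll dRN_0\sigma.$$
This gives $dR\log H \leq M/4 + O(1)$. Moreover $\log(2R\ell) \ll h$, because $h \geq \log d$. So Lemma \ref{lem:lower} shows that $T(z) \gg \sigma w/(dh)$ for all $z \in \mathcal{E}$, once $w$ is large. We insert this into Lemma \ref{lem:upper} and let $w \to \infty$. The number of exceptional points is at most
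$$\sum_{z \in \mathcal{E}} [k(z) : k] \ll \frac{dhN}{\sigma} \ll d^2hRN_0 \ll d^2h\, \ell^{s + n - 1},$$
which is the asserted bound.
\end{proof}

\section{Abel--Jacobi Integrals at CM Points}\label{sec:AJ}

We return to the notation of Section \ref{sec:modular}. We first treat several cusp forms at once, then a single cusp form, and then the CM cycles.

\subsection{A Power Saving for Several Cusp Forms}

\begin{thm}\label{thm:several}
Let $f_1, \ldots, f_r \in S_{2\kappa}(\Gamma)$ be algebraic and linearly independent over $\IC$. Let $1 \leq s < r/2$ and $\delta \geq 0$. Consider the $\nu \in \calN(X)$ for which there is an extension $K/k_\nu$ of degree at most $X^\delta$ such that all $\Lambda_{f_i}$ and $a_{f_i}(\nu)$ lie in a common $K$-vector space of dimension at most $s$. For every $\eps > 0$ their number is
$$O\Big(X^{(1 + 2\delta)\left(1 + \frac{s+2}{r - 2s}\right) + \eps}\Big).$$
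\end{thm}

\begin{proof}
By \eqref{eq:functorial} we may replace $\Gamma$ by a subgroup $\Gamma(N)$, if we also replace $X^\delta$ by a constant multiple. We apply Theorem \ref{thm:counting} with $n = 3$ to the bundle $\calV$ and the forms $\eta_i = \eta_{f_i}$ of Section \ref{sec:surface}, on an affine open subset $U \subseteq Y$. Write $\mathbf{f} = (f_1, \ldots, f_r)$.

We first show that every leaf with $q(\lambda) \neq 0$ is generic. Over $\IH$ the leaves are
$$\tau \mapsto \Big(\lambda,\ \mathbf{c} + \int_{\tau_0}^\tau \mathbf{f}(\tau')\lambda(\tau')^m d\tau'\Big), \qquad (\lambda, \mathbf{c}) \in V(\IC) \times \IC^r.$$
An element $\gamma \in \Gamma$ maps the leaf $(\lambda, \mathbf{c})$ to the leaf $(\gamma\lambda, \mathbf{c} + \phi_\gamma(\lambda^m))$, where $\phi$ is the vector of cocycles \eqref{eq:cocycle} of the $f_i$. Suppose that $G \in \calA_\IC$ vanishes on the leaf $(\lambda, \mathbf{c})$. Then it vanishes on all its $\Gamma$-translates. For fixed $\tau$, the value of $G$ on a leaf is a polynomial in the parameters of the leaf. By Lemma \ref{lem:dense}, this polynomial vanishes on the orbit of $(\lambda, \mathbf{c})$ under $\SL_2(\IC) \ltimes (\calP_\IC^\vee)^r$, which is $\{q = q(\lambda)\} \times \IC^r$. So the ideal of the leaf consists of the functions which vanish on $\{q = q(\lambda)\} \times \IC^r$ in every fibre. It is stable under translations of $x$. It contains no non-zero homogeneous element, because the dilates of this set are dense.

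Next we choose the primitives. Near the image of a point $\tau_1 \in \IH$, choose a linear map $P \mapsto c_P$ from $\calP$ to chains with $\partial c_P = \tau_1 \otimes P$, and let $l_i \in \calP_\IC^\vee$ extend $P \mapsto \int_{c_P} f_i$. Put
$$\xi_i(\lambda) = l_i(\lambda^m) + \int_{\tau_1}^\tau f_i(\tau')\lambda(\tau')^m d\tau'.$$
Near a cusp $\tau_1$ we use the same formula with $l_i = 0$. It is invariant under the stabilizer of the cusp and has moderate growth. So it defines a meromorphic section, since the Gauss--Manin connection is regular singular. In both cases $\nabla\xi_i = \eta_i$, and the value $\xi_i(\nu)$ at $T_\nu$ represents $a_{f_i}(\nu)$. By compactness, finitely many of the resulting discs $\{\lvert u \rvert \leq 1/4\}$ cover $\overline{Y}(\IC)$.

Let $\nu$ be counted in the theorem, with $T_\nu \in U$. By Lemma \ref{lem:CM}, the point $T_\nu$ is exceptional for one of these discs, with $\lambda = \nu$, $d \asymp X^{1/2 + \delta + \eps}$ and $h \asymp X^\eps$. Each CM point comes from at most two orbits of primitive vectors. The result follows after renaming $\eps$.
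\end{proof}

\subsection{Moving Along a Split Prime}

Let $\Gamma = \Gamma(N)$ and let $p \nmid 2N$ be a prime at which $B$ splits. Identify $\calO \otimes \IZ_p$ with $M_2(\IZ_p)$. By strong approximation,
$$\Gamma_p = \{\gamma \in \calO[1/p]^1 \ \vert\ \gamma \equiv 1 \bmod N\}$$
is dense in $\SL_2(\IQ_p)$, and $\Gamma = \Gamma_p \cap \SL_2(\IZ_p)$. For every lattice $M \in \SL_2(\IQ_p)\IZ_p^2$ we fix $\gamma_M \in \Gamma_p$ with $\gamma_MM = \IZ_p^2$. For a basis $e_+, e_-$ of $\IZ_p^2$ put
\begin{align}
M_j = p^j\IZ_pe_+ \oplus p^{-j}\IZ_pe_-, \qquad j \in \IZ. \label{eq:path}
\end{align}

\begin{lem}\label{lem:independent}
If $f \in S_{2\kappa}(\Gamma)$ is non-zero, then the forms $f \vert \gamma_{M_j}$ with $j \geq 0$ are linearly independent.
\end{lem}

\begin{proof}
The stabilizer of $f$ in $\SL_2(\IR)$ is a proper closed subgroup containing the lattice $\Gamma$. Its Lie algebra is stable under $\Gamma$, hence zero. So the stabilizer is discrete and contains $\Gamma$ with finite index. The stabilizer of $f$ in $\Gamma_p$ therefore has compact closure in $\SL_2(\IQ_p)$. This closure contains the maximal compact subgroup $\SL_2(\IZ_p)$, so the stabilizer is $\Gamma$. It follows that $f \vert \gamma_M$ and $M$ have the same stabilizer in $\Gamma_p$.

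For $J \geq 1$, the map $e_+ \mapsto e_+$, $e_- \mapsto e_- + p^{2J - 2}e_+$ fixes $M_0, \ldots, M_{J-1}$ but not $M_J$. By density, some element of $\Gamma_p$ does the same. So $f \vert \gamma_{M_J}$ is not a linear combination of the preceding forms.
\end{proof}

\begin{thm}\label{thm:single}
Let $\Gamma$ be any congruence subgroup and let $f \in S_{2\kappa}(\Gamma)$ be algebraic and non-zero. Let $W \supseteq \Lambda_f$ be a $\IQ$-subspace of $\IC$ of finite dimension $s \geq 1$, and put $\delta = 1/(72s + 96)$. For almost all $\nu$ we have $a_f(\nu) \notin KW$ for every extension $K/k_\nu$ of degree at most $\lvert q(\nu) \rvert^\delta$.
\end{thm}

\begin{proof}
Call $\nu$ bad if the conclusion fails. By \eqref{eq:functorial} we may assume that $\Gamma = \Gamma(N)$. By Lemma \ref{lem:count} it suffices to show, for each fixed $p$ as above, that the number $b(X)$ of bad elements of $\calN_p(X)$ is $o(X^{3/2})$.

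For every integer which is a non-zero square modulo $p$, fix a square root in $\IZ_p^\times$. For $\nu \in \calN_p(X)$ we have $\nu^2 = q(\nu)$ in $\calO$. So $\IZ_p^2$ has a basis $e_\pm$ of eigenvectors of $\nu$ with eigenvalues $\pm\sqrt{q(\nu)}$. Let $M_j(\nu)$ be the lattices \eqref{eq:path} for this basis. They are stable under $\nu$, so
$$S^j\nu = \gamma_{M_j(\nu)}\nu$$
is a primitive vector of $L$ with the same value of $q$. This is well defined on $\Gamma$-orbits and satisfies $S^iS^j = S^{i+j}$. Hence $S$ permutes $\calN_p(X)$.

Put $r = 6s + 8$ and fix $J \geq r$. Suppose that $S^j\nu$ is bad for $r$ indices $j_1 < \ldots < j_r$ in $\{0, \ldots, J - 1\}$, with fields $K_1, \ldots, K_r$. There are only finitely many possibilities, independent of $X$, for the elements $\gamma_i = \gamma_{M_{j_i}(\nu)}$. Fix one of them. By Lemma \ref{lem:independent}, the $f_i = f \vert \gamma_i$ are linearly independent algebraic cusp forms for
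$$\Gamma' = \Gamma \cap \bigcap_i \gamma_i^{-1}\Gamma\gamma_i.$$
Choose the base field of $\Gamma' \bs \IH$ so that the maps to $\Gamma \bs \IH$ induced by the $\gamma_i$ are defined over it, and let $k_\nu'$ be the field of definition of $T_\nu$ on this curve. Then $K = k_\nu'K_1 \cdots K_r$ has degree at most $X^{r\delta} = X^{1/12}$ over $k_\nu'$. By \eqref{eq:functorial}, the space $KW$ contains all $\Lambda_{f_i}$ and $a_{f_i}(\nu)$. Since $(s+2)/(r - 2s) = 1/4$, Theorem \ref{thm:several} shows that there are $O(X^{35/24 + \eps})$ such $\nu$.

For all other $\nu$, fewer than $r$ of the elements $\nu, S\nu, \ldots, S^{J-1}\nu$ are bad. Summing over $\nu \in \calN_p(X)$ and using that $S$ is a permutation, we obtain
$$J\, b(X) \leq r \lvert \calN(X) \rvert + O_J(X^{35/24 + \eps}).$$
As $35/24 < 3/2$ and $J$ is arbitrary, this proves $b(X) = o(X^{3/2})$.
\end{proof}

\subsection{CM Cycles on Kuga--Sato Varieties}

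Let $\Gamma$ be torsion-free and let $\calW_\Gamma$ be a smooth projective compactification over $\Qbar$ of the fibre power $A^m \to Y$. For $B = M_2(\IQ)$ this is the usual Kuga--Sato variety. If $w_{i1}, w_{i2}$ are the coordinates on the $i$th copy of $\IC^2$, then $f \in S_{2\kappa}(\Gamma)$ defines the holomorphic form
$$\Omega_f = f(\tau)\, d\tau \wedge \bigwedge_{i=1}^m dw_{i1} \wedge dw_{i2}$$
of top degree on $\calW_\Gamma$. Let $W_f$ be the $\IQ$-span of $\Lambda_f$ and the periods of $\Omega_f$.

The integral of $dw_1 \wedge dw_2$ over $\alpha \wedge \beta \in H_2(A_\tau, \IQ) = \bigwedge^2B$ is $\lambda(\tau)$, where $\lambda$ is the trace zero part of $\overline{\alpha}\beta$. So integration along the fibres gives an equivariant surjection $H_{2m}(A_\tau^m, \IQ) \to \calP$. It has a unique equivariant section $\iota$, because $\calP$ occurs exactly once in this homology group. At $\tau = T_\nu$, the class $\iota(\nu^m)$ is fixed by the stabilizer of $T_\nu$ in $\SL_2(\IR)$ and is therefore a Hodge class. The fibre is isogenous to a power of an elliptic curve, so its Hodge classes are generated by divisors.

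We let $Z_\nu$ be any algebraic cycle in this fibre, defined over $\Qbar$ and with rational coefficients, whose class is $\iota(\nu^m)$. It has codimension $\kappa$ in $\calW_\Gamma$. Up to non-zero rational factors, the CM cycles of \cite{Schoen}, \cite{Besser}, \cite{Lilienfeldt} are of this form. For a homologically trivial cycle $Z$ of codimension $\kappa$, let $\AJ_f(Z) \in \IC/W_f$ be the integral of $\Omega_f$ over a chain bounding $Z$. It vanishes if the Abel--Jacobi image $\AJ(Z)$ is torsion.

\begin{thm}\label{thm:AJ}
The cycles $Z_\nu$ are homologically trivial. Let $f \in S_{2\kappa}(\Gamma)$ be algebraic and non-zero.
\begin{enumerate}[(i)]
\item For almost all $\nu$ we have $\AJ_f(Z_\nu) \neq 0$, so that $\AJ(Z_\nu)$ has infinite order.
\item As $\nu$ runs over any set of positive upper density, the $\AJ_f(Z_\nu)$ span a $\IQ$-vector space of infinite dimension.
\item For every $\eps > 0$ there is a congruence subgroup $\Gamma_\eps \subseteq \Gamma$ such that, for every congruence subgroup $\Gamma' \subseteq \Gamma_\eps$, only $O(X^{1 + \eps})$ of the $\Gamma'$-orbits $\nu \in \calN(X)$ have torsion Abel--Jacobi image on $\calW_{\Gamma'}$.
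\end{enumerate}
\end{thm}

\begin{proof}
Let $c = \sum_j [\alpha_j, \beta_j] \otimes P_j$ be a chain with endpoints in $\IH$ and $\partial c = T_\nu \otimes \nu^m$. Transport a topological cycle of class $\iota(P_j)$ along $[\alpha_j, \beta_j]$. The boundary of the sum of the resulting chains differs from $Z_\nu$ by boundaries of chains contained in fibres. So $Z_\nu$ is homologically trivial. Since $\Omega_f$ vanishes on the fibres, we obtain the known formula
$$\AJ_f(Z_\nu) \equiv a_f(\nu) \pmod{W_f},$$
compare \cite{Schoen}, \cite{Lilienfeldt}. Now (i) is Theorem \ref{thm:single} for $W = W_f$, and (ii) is the same theorem for arbitrary $W \supseteq W_f$.

For (iii) let $s = \dim W_f$ and choose $r > 2s$ with $(s+2)/(r - 2s) < \eps$. By Lemma \ref{lem:independent} there are $\gamma_1, \ldots, \gamma_r \in B^1$ for which the $f_i = f \vert \gamma_i$ are linearly independent. Put $\Gamma_\eps = \Gamma \cap \bigcap_i \gamma_i^{-1}\Gamma\gamma_i$. Each $\gamma_i$ induces, by an isogeny on the fibres, a dominant rational map $\calW_{\Gamma'} \dashrightarrow \calW_\Gamma$. It pulls $\Omega_f$ back to a non-zero rational multiple of $\Omega_{f_i}$. Together with \eqref{eq:functorial} this shows $W_{f_i} \subseteq W_f$. So if $\AJ(Z_\nu)$ is torsion, then all $a_{f_i}(\nu)$ lie in $W_f$, and Theorem \ref{thm:several} applies with $\delta = 0$.
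\end{proof}

\begin{rem}
Since $m \geq 1$, every correspondence from a curve pulls $\Omega_f$ back to zero by Hodge type. Hence $\AJ_f$ vanishes on algebraically trivial cycles. So Theorem \ref{thm:AJ} also recovers the infinite rank of the Griffiths group, without using \'etale cohomology.
\end{rem}

\section{Cycle Integrals of Meromorphic Modular Forms}\label{sec:cycle}

In this section we relate the cycle integrals of $\omega_\nu^{\mero}$ to the Abel--Jacobi integrals and deduce that they are not all rational.

\subsection{Residues and Closed Geodesics}

Let $\Gamma$ be any congruence subgroup, let $g \in S_{2\kappa}(\Gamma)$ and put
$$\omega = \frac{\lvert q(\nu) \rvert^{1/2}}{\pi}\omega_\nu^{\mero} + g.$$
This form has weight $2\kappa$, has poles of order $\kappa$ at $\Gamma T_\nu$ and vanishes at the cusps. Fix a non-degenerate invariant bilinear form $\langle \cdot, \cdot \rangle$ on $\calP$ with values in $\IQ$. For a small loop around $T_\nu$ and $P \in \calP$ we have
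\begin{align}
\oint \omega(\tau)P(\tau)d\tau = \pm\frac{\langle P, \nu^m \rangle}{\langle \nu^m, \nu^m \rangle} \in \IQ. \label{eq:residue}
\end{align}
Indeed, only the term $\nu(\tau)^{-\kappa}$ contributes. So the left hand side is invariant under the stabilizer of $T_\nu$ in $\SL_2(\IR)$, and such functionals on $\calP_\IC$ form a line. Its value at $P = \nu^m$ is $2i\lvert q(\nu) \rvert^{1/2}/\nu'(T_\nu) = \pm 1$.

A hyperbolic element $\gamma \in \Gamma$ fixes the vector $\mu_\gamma = \gamma - \gamma^{-1} \in V$, which has $q(\mu_\gamma) > 0$. The \emph{cycle integral} of $\omega$ along the closed geodesic of $\gamma$ is
$$I(\omega, \gamma) = \int_{\tau_0}^{\gamma\tau_0} \omega(\tau)\mu_\gamma(\tau)^m d\tau,$$
taken along a path which avoids the poles. By \eqref{eq:residue}, its class modulo $\IQ$ depends neither on $\tau_0$ nor on the path. The following lemma goes back to \cite{Katok} and \cite{GM}.

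\begin{lem}\label{lem:span}
For $\Gamma = \Gamma(N)$, the cycles $[\tau_0, \gamma\tau_0] \otimes \mu_\gamma^m$ with $\gamma$ hyperbolic span $H_1(Y, \calP)$.
\end{lem}

\begin{proof}
Otherwise there is a cocycle $\phi$, not a coboundary, with $\phi_\gamma(\mu_\gamma^m) = 0$ for all hyperbolic $\gamma$. Then $(\operatorname{tr}(\gamma)^2 - 4)\phi_\gamma(\mu_\gamma^m) = 0$ for all $\gamma \in \Gamma$. This contradicts Lemma \ref{lem:dense}.
\end{proof}

\subsection{The Irrationality Theorem}

\begin{thm}\label{thm:cycle}
Assume $S_{2\kappa}(\Gamma) \neq 0$. There are $\delta > 0$ and hyperbolic elements $\gamma_1, \ldots, \gamma_e \in \Gamma$ such that the following holds for almost all $\nu$. For every $g \in S_{2\kappa}(\Gamma)$ and every extension $K/k_\nu$ of degree at most $\lvert q(\nu) \rvert^\delta$, one of the cycle integrals $I(\omega, \gamma_i)$ does not lie in $K$.
\end{thm}

\begin{proof}
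Choose $\Gamma(N) \subseteq \Gamma$, put $Y = \Gamma(N) \bs \IH$ and choose $\gamma_i \in \Gamma(N)$ whose cycles span $H_1(Y, \calP)$. Let $f \in S_{2\kappa}(\Gamma)$ be algebraic and non-zero. By Theorem \ref{thm:single} it suffices to prove that $a_f(\nu) \in K\Lambda_f$ whenever all $I(\omega, \gamma_i)$ lie in $K$. This follows from the reciprocity law for differentials of the third kind.

Let $Y^\circ \subseteq Y$ be the complement of the poles. We view $\eta_\omega : P \mapsto \omega(\tau)P(\tau)d\tau$ and $\eta_f : P \mapsto f(\tau)P(\tau)d\tau$ as closed forms on $Y^\circ$ with values in $\calP_\IC^\vee$, and we identify $\calP^\vee$ with $\calP$ by $\langle \cdot, \cdot \rangle$. The group $H_1(Y^\circ, \calP)$ is spanned by the chosen cycles and by small loops around the poles. By \eqref{eq:residue} and the assumption, the class of $\eta_\omega$ therefore lies in $H^1(Y^\circ, \calP \otimes K)$.

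Its Poincar\'e dual is a locally finite cycle on $Y^\circ$. We represent it by a chain $c$ with coefficients in $\calP \otimes K$, whose boundary at the poles is given by the periods \eqref{eq:residue} and their $\Gamma$-translates. Viewed as a chain for $\Gamma$, it thus satisfies $\partial c = b\, T_\nu \otimes \nu^m$ with $b \in \IQ^\times$. Hence
\begin{align}
\int_c f \equiv b\, a_f(\nu) \pmod{K\Lambda_f}. \label{eq:dual}
\end{align}

Near each pole or cusp $z$ let $\xi_z$ be the primitive of $\eta_f$ obtained by integrating from $z$, and let $\chi_z$ be a cut-off function equal to $1$ near $z$. The form $\alpha = \eta_f - \sum_z d(\chi_z\xi_z)$ is closed and has compact support in $Y^\circ$. Since $\xi_z$ tends to $0$ at $z$, we have $\int_c \alpha = \int_c f$. Moreover $\langle \eta_\omega \wedge \eta_f \rangle = 0$, as both forms are holomorphic. Poincar\'e duality and Stokes' theorem give
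$$\int_c f = \pm\int_{Y^\circ} \langle \eta_\omega \wedge \alpha \rangle = \pm 2\pi i \sum_z \operatorname{Res}_z \langle \eta_\omega, \xi_z \rangle.$$
Up to a constant factor,
$$\langle \eta_\omega, \xi_z \rangle = \omega(\tau)\left(\int_z^\tau f(\tau')(\tau - \tau')^{2m}d\tau'\right)d\tau.$$
At a pole, the inner integral vanishes to order at least $2m + 1 \geq \kappa$. At a cusp, both factors vanish. So all residues are zero, and \eqref{eq:dual} shows that $a_f(\nu) \in K\Lambda_f$.
\end{proof}

\end{document}
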